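\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\RR{{\mathbb R}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{GS}{Theorem (Guo--Song \cite[Theorem 1.1]{GS})}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp criterion for fully nonlinear equations]{A sharp criterion for solvability and interior regularity of fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find an integral condition on a concave elliptic operator $f$ under which $f(\lambda(\theta+\nabla^2u))=e^{\psi+c}$ is solvable on every closed Riemannian manifold, with no sub-solution or curvature assumption, and we show that it is sharp. For example, the problem of Li and Urbas for $f=(\sum\lambda_i^{-p})^{-1/p}$ is always solvable if and only if $p\le 1$. A normalized form of the condition gives interior $C^2$ estimates for general operators with Lipschitz right hand side. Both results come from a maximum principle for three points on a geodesic.
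\end{abstract}

\maketitle

\section{Introduction}

This paper studies two questions about concave elliptic equations of hessian type: which of them can always be solved on a closed Riemannian manifold, and which of them satisfy interior second order estimates. We show that one integral governs both.

Let $n\geq2$ and let $\Gamma\subset\RR^n$ be an open convex symmetric cone with vertex at the origin, containing the positive cone $\Gamma_n$. Throughout, $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ is symmetric and, as in \cite{CNS,GS},
\begin{align}
&f_i=\partial f/\partial\lambda_i>0 \text{ and } f \text{ is concave in }\Gamma, \label{f1}\\
&f>0\text{ in }\Gamma,\quad f=0\text{ on }\partial\Gamma, \label{f2}\\
&f(t\lambda)\to\infty\text{ as }t\to\infty,\text{ for each }\lambda\in\Gamma. \label{f3}
\end{align}
Let $(M,g)$ be a connected Riemannian $n$-manifold with a smooth symmetric $2$-tensor $\theta$. Put $\theta_u=\theta+\nabla^2u$. A function $u$ is \emph{admissible} if the eigenvalues $\lambda(\theta_u)$ lie in $\Gamma$, and $\cE$ denotes the set of smooth admissible functions. For closed $M$ and $\psi\in C^\infty(M)$, we consider
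\begin{equation}\label{main}
F[u]=f(\lambda(\theta_u))=e^{\psi+c},\qquad u\in\cE,\ c\in\RR .
\end{equation}

For $\theta=g$, this equation was solved by Li \cite{Li}, Delano\"e \cite{De} and Urbas \cite{Ur} under extra hypotheses on $f$ or on the curvature. Guan \cite{Gu} and Sz\'ekelyhidi \cite{Sz} proved a priori estimates in the presence of a sub-solution. Guo and Song turned these estimates into an exact criterion. Define
$$f_\infty(\lambda)=\min_i\lim_{R\to\infty}f(\lambda_1,\dots,\lambda_{i-1},R,\lambda_{i+1},\dots,\lambda_n),\qquad F_\infty[u]=f_\infty(\lambda(\theta_u)).$$

\begin{GS}
Equation \eqref{main} has a solution if and only if there are $\overline u,\underline u\in\cE$ with
\begin{equation}\label{gs}
\max_Me^{-\psi}F[\overline u]<\min_Me^{-\psi}F_\infty[\underline u].
\end{equation}
The solution is unique up to a constant, and $e^c$ is the sup-slope $\sigma=\inf_{u\in\cE}\max_Me^{-\psi}F[u]$.
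\end{GS}

Condition \eqref{gs} is automatic when $f_\infty\equiv\infty$. For other operators the theorem leaves open whether it can fail. Its complex analogue does fail, already for the $J$-equation \cite{SW}. On the other hand, Sroka \cite{Sr} proved that it always holds for the quotient $S_2/S_1$ on real surfaces. This suggests the following definition.

\begin{definition}
The operator $f$ is \emph{unobstructed} if \eqref{main} has a solution for every closed $(M,g)$, every $\theta$ with $\cE\neq\emptyset$ and every $\psi$.
\end{definition}

What matters is how fast ellipticity is lost in the direction of a large eigenvalue.

\begin{definition}
We say that $f$ satisfies the \emph{integral condition} if for all $0<h_1<h_2$ there is a nonincreasing function $\kappa:[1,\infty)\to(0,\infty)$ with
\begin{equation}\label{ko}
\int_1^\infty R\,\kappa(R)\,dR=\infty
\end{equation}
such that
\begin{equation}\label{I}
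f_i(\lambda)\geq\kappa(\lambda_i)\qquad\text{whenever } h_1\le f(\lambda)\le h_2\text{ and }\lambda_i\geq1 .
\end{equation}
The \emph{normalized integral condition} is obtained by replacing \eqref{I} with $f_i(\lambda)\geq\kappa(\lambda_i)\sum_jf_j(\lambda)$ for the same $\lambda$ and $i$.
\end{definition}

Our main results are the next three theorems.

\begin{theorem}\label{thm1}
If $f$ satisfies the integral condition, then $f$ is unobstructed. That is, whenever $M$ is closed and $\cE\neq\emptyset$, the equation $F[u]=\sigma e^\psi$ has a solution $u\in\cE$, unique up to a constant, for every $\psi\in C^\infty(M)$.
\end{theorem}

\begin{theorem}\label{thm2}
Suppose that for some $\mu\in\RR^{n-1}$, with $(R,\mu)\in\Gamma$ for large $R$,
\begin{equation}\label{conv}
\int^\infty R\,f_1(R,\mu)\,dR<\infty .
\end{equation}
Then every closed $n$-manifold carries smooth data $g,\theta,\psi$ with $0\in\cE$ for which \eqref{main} has no solution. If $\mu=(1,\dots,1)$, one can take $\theta=g$.
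\end{theorem}

\begin{theorem}\label{thm3}
Suppose $f$ satisfies the normalized integral condition. Let $U'\Subset U\Subset M$ be open sets, and let $u\in C^2(U)$ be a bounded admissible solution of $F[u]=h$, where $h$ is Lipschitz and $\inf_U h>0$. Then
$$\sup_{U'}|\nabla^2u|\le C,$$
where $C$ depends only on $f,g,\theta,U',U$, on upper bounds for $\sup_U|u|$ and $\|h\|_{C^{0,1}(U)}$, and on a lower bound for $\inf_U h$.
\end{theorem}

Theorems \ref{thm1} and \ref{thm2} together give a necessary and sufficient condition whenever the decay of $f_1(R,\mu)$ is uniform in $\mu$. Here are two such classes. Let $\phi$ be a smooth convex function on $(0,\infty)$ with $\phi'<0$, $\phi(0^+)=\infty$ and $\phi(\infty)=0$. The \emph{$\phi$-mean} is the function $f$ on $\Gamma_n$ defined by $\sum_i\phi(\lambda_i/f)=1$.

\begin{corollary}\label{cor1}
Let $f$ be a $\phi$-mean in any dimension, or any operator homogeneous of degree one in dimension two. The following are equivalent.
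\begin{enumerate}
\item $f$ is unobstructed.
\item Equation \eqref{main} with $\theta=g$ is solvable for all closed $(M,g)$ and all $\psi$.
\item $\int^\infty Rf_1(R,1,\dots,1)\,dR=\infty$.
\end{enumerate}
For a $\phi$-mean, these are also equivalent to $\int^\infty\phi=\infty$, and to the validity of the estimate in Theorem \ref{thm3}.
\end{corollary}

In particular, $f=(\sum\lambda_i^{-p})^{-1/p}$ with $p>0$ is unobstructed exactly when $p\le1$. So the problem of Li and Urbas has a negative answer in general, even for $\theta=g$. We do not know an earlier example of this. The hessian quotients
$$f=(S_k/S_l)^{1/(k-l)}\ \text{ on }\Gamma_k,\qquad 0\le l<k\le n,$$
where $S_k$ is the $k$-th elementary symmetric function, fall just on the good side of the threshold.

\begin{corollary}\label{cor2}
Every hessian quotient satisfies the integral condition with $\kappa(R)=cR^{-2}$. If $k-l\le2$, it also satisfies the normalized integral condition.
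\end{corollary}

Interior estimates have so far been obtained for particular operators. They go back to Heinz \cite{He} for the Monge--Amp\`ere equation in the plane. The equation $S_2=1$ was treated by Warren--Yuan \cite{WY} for $n=3$, by Shankar--Yuan \cite{SY} for $n=4$, and recently by Li--Wu for all $n$ (see the account in \cite{Liu}). For quotients with $k-l\le2$, convex and semiconvex solutions were studied in \cite{Lu,LW,DZ}, using special concavity inequalities such as that of Guan--Sroka \cite{GSr}. Qiu--Yan \cite{QY} treated all admissible solutions with constant right hand side, by comparison and doubling arguments. For $k-l\geq3$ the estimate is false \cite{Ur2,Lu}. Theorem \ref{thm3} covers all quotients with $k-l\le 2$, on manifolds and with Lipschitz right hand side. Its hypothesis involves only the first derivatives of $f$.

Two limitations should be stated. First, \eqref{I} is uniform in the remaining eigenvalues, while \eqref{conv} concerns a single $\mu$. We do not decide the operators that satisfy neither. Second, Theorem \ref{thm1} has no hermitian analogue, because the operator $S_n/S_{n-1}$ of the $J$-equation satisfies its hypothesis.

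The proofs compare the slopes of $u$ on two adjacent geodesic segments. Maximum principles in two or three points are classical: see Korevaar \cite{Ko}, Ishii--Lions \cite{IL} and, on manifolds, Andrews--Clutterbuck \cite{AC}. Our observation is that, if the middle point may slide along the geodesic, then at a maximum the hessian there dominates the average of the hessians at the ends, with one diagonal entry much larger. The resulting gain in $f$ takes the place of the third order inequalities in the works above. On closed manifolds we use it to construct the sub-solution that \eqref{gs} requires.

\section{The continuity method}

We first collect some algebraic facts. Let $\cS$ be the set of symmetric matrices with eigenvalues in $\Gamma$, and put $F(B)=f(\lambda(B))$. By \cite{CNS}, $\cS$ is an open convex cone and $F$ is concave on it. Adding a nonnegative matrix preserves $\cS$ and does not decrease $F$.

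We write $B(X)=B(X,X)$, $|B|$ for the operator norm, and $\one=(1,\dots,1)$. Given a unit vector $e$, we decompose $X=X^\perp+X_ee$, and denote by $B^\perp\oplus t$ the quadratic form $X\mapsto B(X^\perp)+tX_e^2$.

\begin{lemma}\label{basic}
Let $B,B'\in\cS$, $\cL=DF(B)$ and $\cF=\cL(I)=\sum f_i$.
\begin{enumerate}
\item $F(B+B')\geq F(B)$, $\cL(B')\geq0$ and $\cL(B)\le F(B)$.
\item If $t\geq B(e)$, then $B^\perp\oplus t\in\cS$ and $F(B^\perp\oplus t)\geq F(B)$.
\item If $F(B)\le h_2$, then $\cF\geq c(f,h_2)>0$.
\item $|B|\le C(\Gamma)\tr B$, unless $f$ is a function of $\sum\lambda_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $t\mapsto F(B+tB')$ is concave and positive on $[0,\infty)$, hence nondecreasing. Together with concavity and $F(0)=0$, this gives (1). For (2), average $B$ with its reflection in $e^\perp$. For (3), choose $T$ with $f(T\one)\geq h_2+1$, and use $f(T\one)\le F(B+TI)\le h_2+T\cF$.

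For (4), recall that $\Gamma\subset\{\sum\lambda_i>0\}$. If the bound fails, $\overline\Gamma$ contains a nonzero vector with zero sum. Its permutations generate the hyperplane $\{\sum\lambda_i=0\}$ as a convex cone, so $\Gamma$ is a half-space. A positive concave function on a hyperplane is constant, so $f$ depends only on $\sum\lambda_i$.
\end{proof}

In the exceptional case of (4) the equation is Poisson's equation, and Theorems \ref{thm1} and \ref{thm3} are classical. We exclude this case in their proofs.

The next lemma says that negative eigenvalues leave room inside the cone. The proof of its first part is the partial uniform ellipticity argument of R.~Yuan \cite{Yu}.

\begin{lemma}\label{neg}
\begin{enumerate}
\item There is $c>0$ such that $(0,\mu)-cN\one\in\Gamma$ whenever $N>0$ and $(-N,\mu)\in\Gamma$.
\item For each $\delta>0$ there is $c>0$ with the following property. If $B\in\cS$, $\lambda_{\min}(B)\le-\delta|B|$ and $B(e)\le c|B|$, then $(B^\perp\oplus|B|)-c|B|I\in\cS$.
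\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k$ be the largest number of nonpositive entries of a vector in $\Gamma$. We may assume $k\geq1$. Fix $v\in\Gamma$ with $v_1,\dots,v_k<0<v_{k+1},\dots,v_n$. If $\lambda_1\le\dots\le\lambda_n$, then $f_1\geq\dots\geq f_n$, and $\sum f_iv_i\geq0$ gives $f_{k+1}\geq c\sum f_i$. Hence $f_j\geq c\sum f_i$ whenever $\lambda_j\le0$. So $f$ is nondecreasing along $(t-N,\mu)-ct\one$, $0\le t\le N$, and by \eqref{f2} this path stays in $\Gamma$.

(2) If not, a limit gives $B\in\overline\cS$ with $\lambda_{\min}(B)<0$, $B(e)\le0$ and $B^\perp\oplus1\in\partial\cS$. Choose a symmetric $Q\neq0$ such that $\tr(Q\,\cdot)$ is nonnegative on $\cS$ and vanishes at $B^\perp\oplus1$. Then $Q\geq0$. Since $B^\perp\oplus B(e)\in\overline\cS$, we get $Q(e)=0$. Hence $Qe=0$ and $\tr(QB)=0$.

Thus $B$ minimizes $\tr(Q\,\cdot)$ on its orthogonal orbit. So $Q$ and $B$ commute, and their eigenvalues are oppositely ordered. As $e\in\ker Q$, $B$ has a nonpositive eigenvalue on $\ker Q$. Its eigenvalues on $(\ker Q)^\perp$ are therefore nonpositive, and they vanish because $\tr(QB)=0$. By the ordering, the others are nonnegative. This contradicts $\lambda_{\min}(B)<0$.
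\end{proof}

For $\theta=g$, gradient estimates go back to \cite{Li,Ur}. We include a two-point proof that covers our setting.

\begin{lemma}\label{grad}
Let $u\in C^2$ be admissible with $F[u]\le h_2$. If $M$ is closed, then $|\nabla u|\le L(g,\theta,f,h_2)$. On an open set $U$, such a bound holds on compact subsets, with $L$ depending also on the subset and on $\sup_U|u|$.
\end{lemma}

\begin{proof}
Let $M$ be closed. Put $\omega(d)=A(1-e^{-Bd})$ with $B$ large, and take $A$ so large that $\omega'\geq1$ on $[0,\operatorname{diam}M]$. Suppose $u(x)-u(y)-\omega(d(x,y))$ has a positive maximum. Identify tangent spaces by parallel transport along a minimizing geodesic from $y$ to $x$, with unit tangent $e$. The second variation of length gives, for $\zeta\perp e$ and $s,t\in\RR$,
$$\nabla^2u_x(\zeta+se)-\nabla^2u_y(\zeta+te)\le-B\omega'(s-t)^2+C\omega'|\zeta|^2 .$$
Put $N=B\omega'/2$, and let $\mu$ be the eigenvalues of $\theta_u(x)$ on $e^\perp$. Taking $\zeta=0$ and $t=0$ shows that $(-N,\mu)\in\Gamma$. Taking $s=0$ shows that $\theta_u(y)\geq\diag(0,\mu)-C\omega'I$. By Lemmas \ref{neg}(1) and \ref{basic}(1), $h_2\geq f((cN-C\omega')\one)$. This is false for large $B$, so $|\nabla u|\le AB$.

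For the local bound at a point $x_*$, restrict to $d(x,x_*)\le\varrho$ and $d(x,y)\le\varrho$, with $\varrho$ small. Subtract also $Kd(x,x_*)^2$, where $K=\varrho^{-2}\osc u$. Choose $A$ with $\omega(\varrho)\geq\osc u$ and $\omega'\geq1+K$ on $[0,\varrho]$. A positive maximum is then interior, and the new term is absorbed by $C\omega'$.
\end{proof}

When $M$ is closed, we replace $\theta$ by $\theta_{u_0}$ for some $u_0\in\cE$, so that $0\in\cE$. We then fix $\tau>0$ with $\lambda(\theta-\tau g)\in\Gamma$ on $M$. The main step is the following proposition, proved in Section \ref{secsub}.

\begin{proposition}\label{key}
Let $M$ be closed and let $f$ satisfy the integral condition. Given $h_1,h_2,H>0$, there is $\delta_0>0$ with the following property. If $u\in\cE$ and $h=F[u]$ satisfies $2h_1\le h\le h_2/2$ and $\|h\|_{C^2}\le H$, then there is $\underline u\in\cE$ with
$$F_\infty[\underline u]\geq h+\delta_0 .$$
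\end{proposition}

\begin{lemma}\label{cont}
If the conclusion of Proposition \ref{key} holds for $(M,g,\theta,f)$, then \eqref{main} is solvable for every $\psi$.
\end{lemma}

\begin{proof}
Put $\psi_t=(1-t)\log F[0]+t\psi$. Suppose $F[u_t]=e^{\psi_t+c_t}$, as holds for $t=0$. Evaluating at the maximum and minimum of $u_t$ bounds $|c_t|$ independently of $t$. Hence there is $\underline u\in\cE$ with $e^{-\psi_t}F_\infty[\underline u]\geq(1+\delta_1)e^{c_t}$, where $\delta_1>0$ is independent of $t$. The pair $(u_t,\underline u)$ then satisfies \eqref{gs} for $\psi_s$ whenever $2\max_M|\psi_s-\psi_t|<\log(1+\delta_1)$. By the theorem of Guo and Song, we reach $t=1$ in finitely many steps.
\end{proof}

\section{The three-point inequality}

In this section $u\in C^2$ is admissible, $|\nabla u|\le L$ and $W=\theta_u$. We work in a fixed compact region of $M$. The constants $C$ and $r_0\in(0,1)$, and those in $O(\cdot)$, depend only on $g,\theta,\Gamma$ and $L$.

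For a unit vector $e\in T_xM$ and $a,b>0$, put
$$r=a+b,\qquad\ell_+=b,\qquad\ell_-=-a,\qquad y_\pm=\exp_x(\ell_\pm e).$$
Subscripts $\pm$ and $0$ denote values at $y_\pm$ and $x$. Tensors at $y_\pm$ are carried to $x$ by parallel transport along the geodesic. Define
$$\Delta(x,e,a,b)=\frac{u(y_+)-u(x)}b+\frac{u(y_-)-u(x)}a+\frac r2\,\theta_x(e).$$
For $r\le r_0$ we have $\Delta\le\Lambda_0:=2L+\sup|\theta|$. Also $\Delta/r\to W_x(e)/2$ as $r\to0$. Given a constant $R\geq1$ and a $C^2$ function $\Phi\geq0$, let
\begin{equation}\label{Z}
Z=\frac{ab}r\big(\Delta-\Phi(x)-Rr\big).
\end{equation}
This function extends continuously by zero to $ab=0$.

\begin{proposition}\label{three}
Suppose $Z$ has a positive local maximum at $(x,e,a,b)$ with $r\le r_0$. Put $P=\Phi(x)+2Rr$. Then $2r\le P\le C$, and
\begin{equation}\label{ends}
W_\pm(e)\le2R+Cr\le3R,\qquad|\ell_\pm|\,|W_\pm|\le CP .
\end{equation}
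Moreover, there are vectors $\xi_\pm$ with
\begin{equation}\label{xi}
\xi_+-\xi_-=\nabla\Phi+O(r),\qquad b\,\xi_++a\,\xi_-=Pe+O(r^2),
\end{equation}
such that for all $X\in T_xM$, $\eta\perp e$ and $\alpha_\pm\in\RR$,
\begin{multline}\label{master}
\sum_\pm\frac1{|\ell_\pm|}\Big[W_\pm(X+\ell_\pm\eta+\alpha_\pm e)-W_0(X)-2\alpha_\pm\langle\xi_\pm,X\rangle-2R\alpha_\pm^2\Big]\\
\le\nabla^2\Phi(X)+(P+Cr)|\eta|^2+CP|X|^2+C\beta(|X|+|\eta|+\beta),
\end{multline}
where $\beta=|\alpha_+|+|\alpha_-|$.
\end{proposition}

\begin{proof}
Since $Z>0$, we have $\Phi+Rr<\Lambda_0$, and this gives the bounds on $P$. Let $m>0$ be the maximum value, and put
$$G_\ell(x,e)=\frac{u(\exp_x\ell e)-u(x)-m}{\ell}+\ell\Big(\frac12\theta_x(e)-R\Big).$$
Then $Z-m=\frac{ab}r(G_b-G_{-a}-\Phi)$. So $G_b-G_{-a}-\Phi$ has a local maximum equal to zero.

\emph{The variations.} Let $x(t)=\exp_x(tX)$, and let $e(t)$ be the parallel transport of $(e+t\eta)/|e+t\eta|$ along $x(t)$. For $(\ell,\alpha)=(\ell_\pm,\alpha_\pm)$, put $y(t)=\exp_{x(t)}((\ell+t\alpha)e(t))$.

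Consider $\gamma(t,s)=\exp_{x(t)}(se(t))$ at $t=0$. The Jacobi field $J=\partial_t\gamma$ has $J(0)=X$ and $J'(0)=\eta$. The field $K=\nabla_t\partial_t\gamma$ is quadratic in $(X,\eta)$, with $K(0)=0$ and $K'(0)=\Rm(e,X)X-|\eta|^2e$. We have $\dot y=J(\ell)+\alpha e$ and $\nabla_t\dot y=K(\ell)+2\alpha J'(\ell)$. Hence, with $V=|X|+|\eta|$,
\begin{equation}\label{var}
\begin{aligned}
\dot y&=X+\ell\eta+\alpha e+O\big(\ell^2(|X|+|\ell||\eta|)\big),\\
\nabla_t\dot y&=2\alpha\eta+\ell\big(\Rm(e,X)X-|\eta|^2e\big)+O(\ell^2V^2+|\ell\alpha|V).
\end{aligned}
\end{equation}

\emph{First derivatives.} Put $v=u(y)-u(x)-m$ and $\xi_\pm=(\nabla u_\pm-\nabla u_0)/\ell_\pm+\theta_0(e,\cdot)^\sharp$. The vanishing of the derivative in $\alpha_\pm$ gives
\begin{equation}\label{first}
\langle\nabla u_\pm,e\rangle-v/\ell=\ell\big(R-\tfrac12\theta_0(e)\big).
\end{equation}
Now $b\xi_++a\xi_-=\nabla u_+-\nabla u_-+r\theta_0(e,\cdot)^\sharp$. By \eqref{first} and $G_b-G_{-a}=\Phi$, its $e$-component is $P$. The derivative in $\eta$ shows that its other components are $O(r^2)$. The derivative in $X$ gives $\xi_+-\xi_-=\nabla\Phi+O(r)$. This proves \eqref{xi}, and also that $\nabla u_+-\nabla u_-=Pe+O(r)$.

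\emph{Second derivatives.} Write $\mathrm{Err}$ for any term that is $O(\ell^2V^2+|\ell\alpha|(V+|\alpha|))$. Then
$$\ell\,\ddot G_\ell=\ddot v-2\alpha\dot v/\ell+2\alpha^2v/\ell^2+\mathrm{Err}.$$
Insert \eqref{var} and \eqref{first}. The two terms containing $\alpha\langle\nabla u_\pm,\eta\rangle$ cancel, and we get
\begin{multline*}
\ell\,\ddot G_\ell=\nabla^2u_\pm(\dot y)-\nabla^2u_0(X)-\frac{2\alpha}\ell\langle\nabla u_\pm-\nabla u_0,X\rangle-\alpha^2(2R-\theta_0(e))\\
+\ell\,\langle\nabla u_\pm,\Rm(e,X)X-|\eta|^2e\rangle+\mathrm{Err}.
\end{multline*}
By Taylor's formula,
$$\theta_\pm(\dot y)-\theta_0(X)=2\alpha\theta_0(e,X)+\alpha^2\theta_0(e)+\ell\big(2\theta_0(X,\eta)+(\nabla_e\theta)(X)\big)+\mathrm{Err}.$$
At the maximum, $\sum_\pm|\ell_\pm|^{-1}\ell_\pm\ddot G_{\ell_\pm}\le\nabla^2\Phi(X)$. The terms $\ell(2\theta_0(X,\eta)+(\nabla_e\theta)(X))$ cancel in this sum. The terms involving $\nabla u_\pm$ and the curvature add up to
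$$\langle\nabla u_+-\nabla u_-,\Rm(e,X)X-|\eta|^2e\rangle=-P|\eta|^2+O(P|X|^2+r|\eta|^2).$$
This proves \eqref{master} with $W_\pm(\dot y_\pm)$ in place of $W_\pm(X+\ell_\pm\eta+\alpha_\pm e)$.

In this version, take $X=\eta=0$ and only one $\alpha_\pm$ nonzero. We obtain the first part of \eqref{ends}. Next take $X=0$ and $\alpha_\pm=0$, and sum over an orthonormal basis $\eta$ of $e^\perp$. Adding the bound for $W_\pm(e)$ gives
$$\sum_\pm|\ell_\pm|\big(\tr W_\pm-C\ell_\pm^2|W_\pm|\big)\le CP.$$
For small $r_0$, Lemma \ref{basic}(4) yields the second part of \eqref{ends}. By this bound and \eqref{var}, replacing $\dot y_\pm$ with $X+\ell_\pm\eta+\alpha_\pm e$ produces an error of the size allowed in \eqref{master}.
\end{proof}

From \eqref{xi} we obtain
\begin{equation}\label{xi2}
\Big|\xi_\pm-\frac Pr\,e\Big|\le|\nabla\Phi|+Cr .
\end{equation}

\begin{corollary}\label{block}
In the situation of Proposition \ref{three}, put $\overline W=\frac brW_-+\frac arW_+$. Then for all $X$,
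\begin{multline}\label{blk}
\overline W(X^\perp)+\Big(2R+\frac{2\Phi}r\Big)X_e^2\\
\le W_0(X)+\frac{ab}r\nabla^2\Phi(X)+2|\nabla\Phi||X_e||X|+Cr|X|^2 .
\end{multline}
If $h=F[u]$ is Lipschitz and $\mu$ denotes the eigenvalues of $\overline W$ on $e^\perp$, then
\begin{equation}\label{low}
f(2R+Cr,\mu)\geq h_0-r\operatorname{Lip}(h).
\end{equation}
\end{corollary}

\begin{proof}
Take $\eta=0$ and $\alpha_\pm=-X_e$ in \eqref{master}, multiply by $ab/r$ and use \eqref{xi2}. This gives \eqref{blk}. By concavity, $F(\overline W)\geq\frac brh_-+\frac arh_+$. So \eqref{low} follows from \eqref{ends} and Lemma \ref{basic}(2).
\end{proof}

\section{Construction of sub-solutions}\label{secsub}

We now prove Proposition \ref{key}. Normalize $\min u=0$. By Lemma \ref{grad}, $|\nabla u|\le L$ and $u\le D:=L\operatorname{diam}M$. Constants in this section may depend on $g,\theta,f,h_1,h_2,H$. Those written $C_A$ may also depend on the parameter $A$ below.

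We may assume $\kappa(R)\le R^{-2}$. Indeed, for monotone $\kappa$, condition \eqref{ko} is equivalent to $\sum_j4^j\kappa(2^j)=\infty$, and this persists for $\min(\kappa,R^{-2})$.

\begin{proposition}\label{radius}
There are constants $A,C_2\geq1$ and $\varepsilon_0\in(0,1/4)$ with the following property. Let $\Lambda>0$, $R\geq1$ and $\Phi=\Lambda e^{Au}$. If $Z$ has a positive local maximum at a point with $r\le r_0$ and $Rr\le\varepsilon_0\Lambda$, then
$$R\,\kappa(4R)\le C_2\,r .$$
\end{proposition}

\begin{proof}
We choose $A$ in Step 2, and then take $\varepsilon_0$ small depending on $A$. At the maximum,
$$r\le Rr\le\varepsilon_0\Phi,\qquad P\le2\Phi\le C .$$
So $r$ is small and $\Phi/r$ is large. Let $\cL=DF(W_0)$ and $\cF=\cL(I)\geq c$. Since $\cL(\theta-\tau g)\geq0$,
\begin{equation}\label{Lu}
\cL(\nabla^2u)\le h_2-\tau\cF,\qquad\cL(\nabla^2\Phi)\le C_A(1+\cF).
\end{equation}

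\emph{Step 1. For any $\delta\in(0,1)$, if $\varepsilon_0$ is small depending on $A$ and $\delta$, then}
\begin{equation}\label{semi}
W_\pm\geq-\frac{\delta\Phi}{|\ell_\pm|}\,I .
\end{equation}
Suppose this fails for $B=W_+$; the other case is symmetric. Then $|B|\geq\delta\Phi/r$. By \eqref{ends},
$$\lambda_{\min}(B)\le-\frac\delta C|B|,\qquad B(e)\le3R\le\frac{3\varepsilon_0}\delta|B|.$$
By Lemma \ref{neg}(2), $(B^\perp\oplus|B|)-c|B|I\in\cS$ with $c=c(\delta)$. Also $B^\perp\oplus3R\in\cS$. Take the convex combination with weight $\delta\Phi/(r|B|)$ on the first matrix, and increase its last entry. This gives
$$\Big(W_+^\perp\oplus\frac{2\Phi}r\Big)-c\delta\frac\Phi r\,I\in\cS .$$
Now take $\eta=0$, $\alpha_+=-X_e$ and $\alpha_-=0$ in \eqref{master}. By \eqref{xi2},
$$\frac1b\Big[\Big(W_+^\perp\oplus\frac{2\Phi}r\Big)-C_AI-W_0\Big]+\frac1a\,[W_--W_0]\le\nabla^2\Phi+CI .$$
Apply $\cL$. By concavity, $\cL(W_--W_0)\geq h_--h_0\geq-Ca$. Lemma \ref{basic}(1) and \eqref{Lu} therefore give
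$$\frac1b\Big[\Big(c\delta\frac\Phi r-C_A\Big)\cF-h_2\Big]\le C_A(1+\cF).$$
This is impossible for small $\varepsilon_0$, because $b\le1$, $\cF$ is bounded below and $\Phi/r\geq1/\varepsilon_0$.

\emph{Step 2. For a suitable $A$, we have $\cF\le C_A$.}
Put $z=Au$, $w=(\nabla z)^\perp$ and $\Theta=|\nabla z|^2/2$. In \eqref{master} take
$$\eta=X_e\,w,\qquad\alpha_\pm=-\ell_\pm\langle w,X\rangle-\Theta\ell_\pm^2X_e .$$
Then $X+\ell_\pm\eta+\alpha_\pm e=T_\pm X$, where
$$T_\pm X=X+\ell_\pm\big(X_ew-\langle w,X\rangle e\big)-\Theta\ell_\pm^2X_ee .$$
The term of first order in $\ell_\pm$ is skew-symmetric. So $|T_\pm^TT_\pm-I|\le C_*\ell_\pm^2$, where $C_*\geq1$ depends only on $A$ and $L$.

By \eqref{xi} and $\nabla\Phi=\Phi\nabla z$,
$$-2\sum_\pm\frac{\alpha_\pm\langle\xi_\pm,X\rangle}{|\ell_\pm|}\geq2\Phi\langle w,X\rangle\langle\nabla z,X\rangle+P|\nabla z|^2X_e^2-C_Ar|X|^2 .$$
On the right of \eqref{master} we have $\nabla^2\Phi(X)=\Phi\nabla^2z(X)+\Phi\langle\nabla z,X\rangle^2$ and $P|\eta|^2=P|w|^2X_e^2$. Observe that
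$$\langle\nabla z,X\rangle^2-2\langle w,X\rangle\langle\nabla z,X\rangle\le\langle\nabla z,e\rangle^2X_e^2 .$$
Since $\Phi\le P$, all the terms quadratic in $\nabla z$ are absorbed. The remaining errors are at most $(CP+C_ARr)|X|^2$. So for small $\varepsilon_0$,
\begin{equation}\label{tilt}
\sum_\pm\frac1{|\ell_\pm|}\big(T_\pm^TW_\pm T_\pm-W_0\big)\le A\Phi\,\nabla^2u+C_1\Phi\,I,
\end{equation}
where $C_1$ is independent of $A$. We fix $A=\max\{1,(C_1+3)/\tau\}$, and apply Step 1 with $\delta=1/(2C_*)$.

By Ostrowski's theorem \cite[Theorem 4.5.9]{HJ}, the ordered eigenvalues of $T_\pm^TW_\pm T_\pm$ are $\vartheta_i\lambda_i(W_\pm)$ with $|\vartheta_i-1|\le C_*\ell_\pm^2$. By \eqref{semi},
$$\vartheta_i\lambda_i\geq(1-C_*\ell_\pm^2)\lambda_i-|\ell_\pm|\Phi .$$
Hence $T_\pm^TW_\pm T_\pm+|\ell_\pm|\Phi I$ lies in $\cS$, and its $F$-value is at least $(1-C_*\ell_\pm^2)h_\pm$. By concavity,
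$$\cL\big(T_\pm^TW_\pm T_\pm-W_0\big)\geq h_\pm-h_0-C_A\ell_\pm^2-|\ell_\pm|\Phi\cF .$$
Since $\|h\|_{C^2}\le H$, we have $\sum_\pm(h_\pm-h_0)/|\ell_\pm|\geq-Cr$. Applying $\cL$ to \eqref{tilt} and using \eqref{Lu}, we find
$$-C_Ar-2\Phi\cF\le A\Phi(h_2-\tau\cF)+C_1\Phi\cF .$$
Thus $\cF\le Ah_2+C_Ar/\Phi\le C_A$.

\emph{Step 3. Conclusion.}
We have $2|\nabla\Phi||X_e||X|\le\frac\Phi rX_e^2+C_Ar|X|^2$. So \eqref{blk} gives
$$\overline W^\perp\oplus\frac\Phi r\le W_0+\frac{ab}r\nabla^2\Phi+C_Ar\,I .$$
Recall that $\Phi/r\geq4R$. Concavity, \eqref{Lu} and Step 2 give $f(4R,\mu)\le h_0+C_Ar$. By \eqref{low}, $f(3R,\mu)\geq h_0-Cr$. For small $\varepsilon_0$, both values lie in $[h_1,h_2]$. Hence \eqref{I} yields
$$R\,\kappa(4R)\le\int_{3R}^{4R}f_1(t,\mu)\,dt\le C_Ar .\qedhere$$
\end{proof}

From now on $A$ is fixed. Iterating the proposition produces one scale at which $u$ is well controlled. Let $K\geq4$ be large and $\varepsilon>0$ be small; they will be chosen at the end. The constants $C$, $C_j$ below do not depend on them. Put
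$$R_j=2^j,\qquad\rho_j=\varepsilon R_j\,\kappa(KR_j)\le\varepsilon/R_j .$$

\begin{lemma}\label{scale}
There is an index $J\geq1$, independent of $u$ and $h$, such that $R=R_J$ and $\rho=\rho_J$ satisfy
$$u(\exp_x2\rho e)+u(\exp_x(-2\rho e))-2u(x)\le C\rho^2R$$
for all $x\in M$ and all unit $e\in T_xM$.
\end{lemma}

\begin{proof}
Assume $\varepsilon\le\min\{1/C_2,r_0/4\}$. Starting from $\Lambda_0$, define
$$\Lambda_j=\Lambda_{j-1}-\frac{\varepsilon_0}2e^{-AD}R_j\rho_j .$$
By \eqref{ko}, $\sum R_j\rho_j=\infty$. Let $J\geq1$ be the first index with $\Lambda_J<R_J\rho_J$. We claim that for $0\le j<J$,
\begin{equation}\label{ind}
\Delta\le\Lambda_je^{Au(x)}+R_jr\qquad\text{whenever }r\le r_0 .
\end{equation}
This is clear for $j=0$. Suppose it holds for $j-1$ and fails for $j$. Then $Z$, formed with $\Phi=\Lambda_je^{Au}$ and $R=R_j$, has a positive maximum over $\{r\le r_0\}$. At that point,
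$$\tfrac12R_jr<(\Lambda_{j-1}-\Lambda_j)e^{Au},\qquad\text{so}\qquad r<\varepsilon_0\rho_j<r_0 .$$
Thus the maximum is interior, and $R_jr\le\varepsilon_0R_j\rho_j\le\varepsilon_0\Lambda_j$. Proposition \ref{radius} gives $r\geq R_j\kappa(4R_j)/C_2\geq\rho_j$, a contradiction.

Finally, $\Lambda_{J-1}\le2R_J\rho_J$. The lemma is \eqref{ind} with $j=J-1$ and $a=b=2\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We mollify $u$ at the scale $\rho$ of Lemma \ref{scale}. Use normal coordinates at $x$, and let $\Delta_0$ be the Euclidean Laplacian. By Lemma \ref{basic}(4), $\Delta_0u\geq c|W|-C$ on $B_{2\rho}$. By Lemma \ref{scale}, the mean of $u-u(x)$ over $\partial B_{2\rho}$ is at most $C\rho^2R$. The Green function of $B_{2\rho}$ with pole at the center is at least $c\rho^{2-n}$ on $B_\rho$, and its integral is $O(\rho^2)$. Green's formula therefore gives
\begin{equation}\label{avg}
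\rho^{-n}\int_{B_\rho(x)}|W|\le C_3R .
\end{equation}

Fix a smooth radial probability density $\chi$ supported in the unit ball, and put
$$u_\rho(x)=\int_{T_xM}u(\exp_x\rho v)\chi(v)\,dv,\qquad\widetilde W(x)=\int_{T_xM}W(\exp_x\rho v)\chi(v)\,dv,$$
with parallel transport understood. By concavity, $\widetilde W\in\cS$ and $F(\widetilde W)\geq h-C\rho$. Differentiate $u_\rho$ twice, using \eqref{var} with $\eta=0$ and $\alpha=0$. By \eqref{avg} and $\rho R\le1$,
$$|\theta_{u_\rho}-\widetilde W|\le C(\rho+\rho^2R)\le C_4\rho .$$
Let $t=C_4\rho/\tau$, which is less than $1/2$ for small $\varepsilon$, and set $\underline u=(1-t)u_\rho$. Then
$$\theta_{\underline u}\geq(1-t)\widetilde W+t(\theta-\tau g).$$
So $\underline u\in\cE$. Moreover, for some $C_5\geq2$ and all small $\varepsilon$,
$$F[\underline u]\geq h-C_5\rho\geq h_1,\qquad\theta_{\underline u}\le C_5R\,g .$$

We now fix $K=2C_5$, and then fix $\varepsilon\le1/2$ small enough for all of the above. Raise any one eigenvalue of $\theta_{\underline u}$ to $C_5R$, and then to $2C_5R$. Either $f$ exceeds $h_2$ along the way, or by \eqref{I} it increases by at least
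$$C_5R\,\kappa(KR)=C_5\rho/\varepsilon\geq2C_5\rho .$$
Hence $F_\infty[\underline u]\geq\min\{h_2,h+C_5\rho\}$. Since $\rho$ is independent of $u$ and $h$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Existence follows from Proposition \ref{key} and Lemma \ref{cont}. Uniqueness and the identity $e^c=\sigma$ are part of the theorem of Guo and Song.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The obstruction will be a totally geodesic hypersurface. Fix $R_0$ with $(R_0,\mu)\in\Gamma$, taking $R_0=1$ if $\mu=\one$. By \eqref{conv} and Fubini's theorem, $m=\lim_{R\to\infty}f(R,\mu)$ is finite and $E(R)=m-f(R,\mu)$ is integrable at infinity. So the inverse function $E^{-1}$ is integrable at $0$.

Choose $T>0$ with $f(T\one)\geq m+1$. For $R\geq R_0+T$ we have $f(R,\mu+T\one)\geq m+1$. By concavity,
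\begin{equation}\label{shift}
f(R,\mu+t\one)\geq m-E(R)+t/T\qquad\text{for }R\geq R_0+T,\ 0\le t\le T .
\end{equation}

Every $n$-manifold contains an open set diffeomorphic to $(-2,2)\times\mathbb T^{n-1}$, with coordinates $(s,x)$. On $\{|s|\le1\}$ put
$$g=ds^2+e^{s^2}\sum dx_j^2,\qquad\theta=R_0\,ds^2+e^{s^2}\sum\mu_j\,dx_j^2 .$$
Extend $g$ to $M$, and extend $\theta$ by a convex combination with $g$. Then $0\in\cE$, and $\theta=g$ if $\mu=\one$. The hypersurface $\Sigma=\{s=0\}$ is totally geodesic. For $\underline u=V(|s|)$ and $0<|s|<1$,
$$\lambda(\theta_{\underline u})=\big(R_0+V'',\ \mu+|s|V'\one\big).$$

Fix a cutoff function $\chi_1$ that equals $1$ on $[0,1/2]$ and $0$ near $1$. Let $\varepsilon>0$ be small, and let $s_1>0$ be small depending on $\varepsilon$. Take a cutoff function $\chi_2$ that equals $1$ on $[0,s_1]$ and is supported in $[0,2s_1]$. Define $V$ by
$$V'(s)=\chi_1(s)\Big(\varepsilon+\int_0^s\chi_2(t)\big(E^{-1}(\varepsilon t/T)-R_0\big)\,dt\Big).$$
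For small $s_1$, we have $E^{-1}(\varepsilon t/T)\geq R_0+T$ on $(0,2s_1]$, and the integral is at most $\varepsilon$. Thus $0\le V'\le2\varepsilon$ and $V''\geq-C\varepsilon$. Extend $\underline u$ by a constant to all of $M$.

For small $\varepsilon$, $\underline u$ is smooth and admissible off $\Sigma$, and $F[\underline u]$ has a positive lower bound there. For $0<|s|\le s_1$, \eqref{shift} gives
$$F[\underline u]\geq m-\varepsilon|s|/T+|s|V'/T\geq m .$$
We can therefore choose $\psi\in C^\infty(M)$ with $e^\psi=m$ on $\Sigma$ and $e^\psi\le F[\underline u]$ off $\Sigma$.

Suppose $u\in\cE$ solves $F[u]=e^{\psi+c}$. At a maximum point of $u|_\Sigma$ we have $\theta_u|_{T\Sigma}\le\diag(\mu)$. By Lemma \ref{basic}(2), $e^cm\le f(R,\mu)<m$ for some $R$. So $c<0$.

On the other hand, $\underline u$ has a convex corner along $\Sigma$, because $V'(0)=\varepsilon>0$. So the maximum of $\underline u-u$ is attained off $\Sigma$. At that point $e^{\psi+c}=F[u]\geq F[\underline u]\geq e^\psi$. So $c\geq0$, a contradiction.
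\end{proof}

\section{Interior estimates and examples}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix $x_*\in U'$ and a small $\varrho>0$ such that $B_{3\varrho}(x_*)\Subset U$ is a normal ball. By Lemma \ref{grad}, $|\nabla u|\le L$ on $B_{2\varrho}(x_*)$. Choose $h_1,h_2$ with $2h_1\le h\le h_2/2$, and assume as before that $\kappa\le R^{-2}$. The function
$$E(R)=\int_R^\infty\kappa(t)\,dt$$
is convex, strictly decreasing and $1$-Lipschitz. By \eqref{ko}, $\int^\infty E=\infty$.

Let $B$ be a large constant, fixed below. Let $r_1\le\min\{r_0,\varrho\}$ be small depending on $B$. For large $N$, define $\omega$ on $[0,r_1]$ by
$$\omega(0)=0,\qquad E\big(2\omega'(r)\big)=E(N)+Br .$$
Then $\omega$ is concave, $\omega'\geq1$ and $2\omega'(0)=N$. Since $\omega'$ is convex, $\omega(r)/r\geq\omega'(r/2)$. Hence
\begin{equation}\label{gap}
E\big(2\omega'(r)\big)-E\big(2\omega(r)/r\big)\geq Br/2 .
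\end{equation}
Since $\int^\infty E=\infty$, we have $\omega(r_1)\to\infty$ as $N\to\infty$. Fix $N$ with $\omega(r_1)\geq\Lambda_0$.

Put $d=d(x,x_*)$ and $K=\Lambda_0/\varrho^2$. We claim that
\begin{equation}\label{claim}
\Delta\le Kd^2+\omega(r)\qquad\text{for }d\le\varrho,\ r\le r_1 .
\end{equation}
Taking $x=x_*$ and $r\to0$ then gives $\theta_u(x_*)\le Ng$. By Lemma \ref{basic}(4), this proves the theorem.

If \eqref{claim} fails, then $\frac{ab}r(\Delta-Kd^2-\omega(r))$ has a positive maximum. Since $\Delta\le\Lambda_0$, it occurs where $d<\varrho$ and $r<r_1$. Replace $\omega$ by its tangent line at that value of $r$. The point is then a positive local maximum of \eqref{Z}, with $R=\omega'$ and $\Phi=Kd^2+\omega-r\omega'$. Here $\omega,\omega',r$ denote the values at the maximum. We have $\nabla^2\Phi\le Cg$ and
$$2|\nabla\Phi||X_e||X|\le\frac{2Kd^2}rX_e^2+2Kr|X|^2 .$$
So \eqref{blk} becomes
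\begin{equation}\label{up}
W_0\geq\Big(\overline W^\perp\oplus\frac{2\omega}r\Big)-Cr\,I .
\end{equation}
By \eqref{low} and Lemma \ref{basic}(3), there is $C'>C$ with
$$f(2\omega'+C'r,\ \mu+C'r\one)\geq h_0 .$$
The constants $C$ and $C'$ do not depend on $B$ or $N$. Fix $B=8C'$, and put $t_0=2\omega'+C'r$ and $t_1=2\omega/r-C'r$. By \eqref{gap}, $E(t_0)-E(t_1)\geq2C'r$. Consider the path
$$\nu(t)=\big(t,\ \mu+(C'r-E(t_0)+E(t))\one\big),\qquad t_0\le t\le t_1 .$$
Wherever $h_1\le f(\nu)\le h_2$, the normalized integral condition gives, for almost every $t$,
$$\frac d{dt}f(\nu)=f_1-\kappa(t)\sum_{j\geq2}f_j\geq0 .$$
So the path stays in $\Gamma$, and $f(\nu(t_1))\geq h_0$. But $\nu(t_1)\le(2\omega/r,\mu)-C'r\one$ in each entry. By \eqref{up}, $h_0=F(W_0)>f(\nu(t_1))$. This contradiction proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Clearly (1) implies (2), and (2) implies (3) by Theorem \ref{thm2}.

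Let $f$ be a $\phi$-mean. It is homogeneous of degree one and $\{f\geq1\}=\{\sum\phi(\lambda_i)\le1\}$ is convex. Also $f\le\min_i\lambda_i/\phi^{-1}(1)$. It follows that $f$ satisfies \eqref{f1}--\eqref{f3}. With $t_j=\lambda_j/f$,
$$f_i=\frac{|\phi'(t_i)|}{\sum_jt_j|\phi'(t_j)|}.$$
We have $\phi^{-1}(1)\le\min_jt_j\le\phi^{-1}(1/n)$, and $t|\phi'(t)|\le2\phi(t/2)$ by convexity. So the denominator lies between two positive constants. Therefore $f_i$ is comparable to $|\phi'(\lambda_i/f)|$, and $\sum f_j$ is bounded. Thus (3) is equivalent to $\int^\infty\phi=\infty$. In that case both integral conditions hold, with $\kappa(R)=c|\phi'(R/h_1)|$, and Theorems \ref{thm1} and \ref{thm3} apply.

Conversely, suppose the estimate of Theorem \ref{thm3} holds. By Lemma \ref{grad}, the functions $u$ in Proposition \ref{key} then have $\lambda(\theta_u)$ in a fixed compact subset of $\Gamma$. So the conclusion of that proposition holds with $\underline u=u$, and $f$ is unobstructed by Lemma \ref{cont}.

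Finally let $n=2$, let $f$ be homogeneous of degree one, and assume (3). Put $m=\lim_{R\to\infty}f(R,1)$. If $m=\infty$, then $f_\infty\equiv\infty$ by \cite[Lemma 3.1]{GS}, and \eqref{gs} is automatic. If $m<\infty$, then $\Gamma=\Gamma_2$ and $f(\lambda)\le m\lambda_2$. On $\{f\geq h_1\}$, homogeneity and concavity give
$$f_1(\lambda)=f_1(\lambda_1/\lambda_2,1)\geq f_1(m\lambda_1/h_1,1).$$
By symmetry the integral condition holds, and Theorem \ref{thm1} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We may assume $k\geq2$. Let $\lambda\in\Gamma_k$ and $t=\lambda_i\geq1$, and let $\mu$ consist of the other entries. Put $q_j=S_j(\mu)/S_{j-1}(\mu)$ for $1\le j\le k$. Then $q_1,\dots,q_{k-1}>0$ and $S_j(\lambda)=S_{j-1}(\mu)(t+q_j)$. Newton's inequalities give $q_{j+1}\le(1-\frac1n)q_j$.

Let $\vartheta=q_l/(t+q_l)$ if $l\geq1$, and $\vartheta=1$ if $l=0$. Then
$$f^{k-l}=\vartheta\,q_{l+1}\cdots q_{k-1}(t+q_k),\qquad(k-l)\frac{f_i}f\geq\frac{\vartheta}{n(t+q_k)}.$$
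The first identity shows that $q_k\le f$, and that $f\le q_l$ if $l\geq1$. Hence $\vartheta\geq f/(t+f)$ and
$$f_i\geq\frac{f^2}{n^2(t+f)^2}.$$
This is the integral condition.

Next, $(k-l)\sum_jf_j/f\le nS_{k-1}(\lambda)/S_k(\lambda)$. If $k-l=1$, this says $\sum f_j\le n$, and we are done. If $k-l=2$, it gives
$$n^2\frac{f_i}{\sum_jf_j}\geq\vartheta\,\frac{q_{k-1}}{t+q_{k-1}}=\frac{f^2}{(t+q_k)(t+q_{k-1})}.$$
If $q_{k-1}\le t$, the last expression is at least $f^2/(4t^2)$. Otherwise the middle expression is at least $1/4$. This is the normalized integral condition.
\end{proof}

\end{document}
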